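\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pa}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S^2}
\newcommand{\CIc}{\mathcal C^\infty_{\mathrm c}}
\newcommand{\Lb}{\underline L}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\ep}{\epsilon}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}
\title[Nonlinear waves on extremal Kerr]{Non-trapping estimates and nonlinear waves on extremal Kerr}
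\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove small data global existence and decay for semilinear systems with the null form $g^{-1}(d\psi,d\psi)$ on the extremal Kerr black hole, without symmetry assumptions. The solutions decay almost like $\tau^{-1/2}$ up to the event horizon, while generically their transversal derivatives grow almost like $\tau^{1/2}$. The main ingredient is an estimate on polynomially growing spaces which loses no derivatives relative to non-trapping estimates, although trapping and superradiance meet at the degenerate horizon.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to solve nonlinear wave equations globally on the extremal Kerr black hole, with no symmetry imposed on the solution. The equations are the systems
\begin{equation}\label{eq:main}
\Box_g\psi^A=\Gamma^A_{BC}(\psi)\,g^{-1}(d\psi^B,d\psi^C)
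\end{equation}
for a vector valued function $\psi$, with $\Gamma^A_{BC}=\Gamma^A_{CB}$ smooth near $0$. Wave maps into an arbitrary target are of this form. We show that small solutions are global and decay, even though their first derivatives generically grow without bound.

We normalize the mass and the specific angular momentum to $1$. In ingoing coordinates $(v,r,\theta,\varphi_*)$ the event horizon is then $r=1$, and we pose data on the spacelike hypersurface $\Sigma=\{v=r,\ r\geq1\}$. Decay is measured by a hyperboloidal time function $\tau$, defined in Section~\ref{ss:ntnot}. Up to a bounded error, $\tau$ is advanced time near the horizon and retarded time near infinity.

Trapping forces a loss of derivatives in decay estimates, which is an obstacle for equations such as \eqref{eq:main}. On subextremal black holes the trapping is normally hyperbolic in the sense of Wunsch and Zworski \cite{WZ}. For such trapping, Hintz and Vasy \cite{HV} showed that the loss disappears on weaker function spaces, in particular on spaces which allow exponential growth. Schematically, near the trapped set,
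\begin{equation}\label{eq:HV}
\|e^{-\nu t}u\|_{H^s}\lesssim\|e^{-\nu t}\Box_gu\|_{H^{s-1}}+\text{incoming and lower order terms},\qquad\nu>0.
\end{equation}
Their work on quasilinear waves \cite{HV2} combines an estimate of this type with a lossy one on decaying spaces. Nonlinear waves on subextremal Kerr are by now well understood \cite{Luk,DHRT}, up to and including the Einstein equations \cite{Hintz,Szeftel}.

This picture breaks down at extremality. There is no red-shift, the trapped set reaches the horizon, and trapped and superradiant frequencies are no longer separated; see the introduction of \cite{DRSR}. For linear waves, Aretakis proved decay in axisymmetry and found the horizon instability \cite{A1,A2}, and Teixeira da Costa \cite{TdC} proved mode stability. Gajic \cite{G} treated fixed azimuthal modes with $|m|\geq2$ under a qualitative integrability assumption. He found that on the horizon, generically and up to oscillating factors,
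\begin{equation}\label{eq:G}
\psi\sim\tau^{-1/2},\qquad\pa_r\psi\sim\tau^{1/2},
\end{equation}
as predicted in \cite{CGZ}. Fang, Giorgi and Wan \cite{FGW} proved linear decay without symmetry on slowly rotating extremal Kerr--Newman. For null form equations, Angelopoulos, Aretakis and Gajic \cite{AAG} proved global existence on extremal Reissner--Nordstr\"om, where there is no ergoregion and first derivatives stay bounded. As pointed out in \cite{G}, the behavior \eqref{eq:G} is beyond their method. Our main result is that it does not lead to singularities.

\begin{thm}\label{thm:main}
Let $0<\alpha\leq1/12$. There is $s$ such that for every $R>1$ and every $\Gamma$ there are $\ep_0,C>0$ with the following property. For smooth Cauchy data on $\Sigma$, supported in $r\leq R$ and of norm $\ep\leq\ep_0$ in $H^s\times H^{s-1}$, equation \eqref{eq:main} has a unique smooth solution on $\{v\geq r,\ r\geq1\}$. It satisfies
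\begin{align*}
|\psi|&\leq C\ep\,r^{-1}\la\tau\ra^{-1+\alpha}\min\Big(\la\tau\ra,\frac{r^2}{r-1}\Big)^{1/2},\\
|\pa_r\psi|&\leq C\ep\la\tau\ra^{1/2+\alpha}\qquad\text{for }r\leq2.
\end{align*}
\end{thm}

Here $\pa_r$ is taken in ingoing coordinates, and the data need not vanish at the horizon. The growth allowed by the second estimate does occur.

\begin{thm}\label{thm:growth}
There is a non-zero linear functional $I$ on the space of smooth compactly supported data with the following property. If $I(\psi_0,\psi_1)\neq0$ and $\ep>0$ is sufficiently small, the solution of \eqref{eq:main} with data $\ep(\psi_0,\psi_1)$ satisfies
\[
\liminf_{T\to\infty}\ T^{-1/2+3\alpha}\sup_{\tau\leq T,\ r\leq2}|\pa_r\psi|>0.
\]
\end{thm}

The main step is Theorem~\ref{thm:nt}, a global counterpart of \eqref{eq:HV} on extremal Kerr. In it the exponential weight is replaced by a power $t^{-b}$, with $b$ \emph{independent of the number of derivatives}. The proof uses neither a red-shift nor normal hyperbolicity. Its multiplier is constant in $r$ on each component of the characteristic set, so it does not see the trapping, and the errors it creates lie in the elliptic region.

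The other input is a linear decay estimate with a fixed loss of derivatives. We know of no published version covering all azimuthal modes, so we derive it from resolvent bounds which are uniform in the extremal limit. These use Whiting's transform \cite{Wh,SR} in the form given by Petersen and Vasy \cite{PV}. The two inputs are combined by the classical device of interpolating between a decaying low norm and a growing high norm. We do not treat quasilinear equations, and we do not optimize $s$.

The resolvent bounds are proved in Section~\ref{s:res}, the non-trapping estimate in Section~\ref{s:nt}, and the two theorems in Section~\ref{s:nl}.

\section{Resolvent estimates on the real line}\label{s:res}

\subsection{Notation and definitions}\label{ss:resnot}

In this section the mass is $1$ and $a=\sqrt{1-d^2}$ with $0<d\leq1/2$. All constants are independent of $d$ and of the frequencies.

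\begin{itemize}[leftmargin=0.8cm]
\item Let $r_+=1+d$, $y=r-r_+$, $\Delta=y(y+2d)$, $p=r^2+a^2$ and $\rho^2=r^2+a^2\cos^2\theta$. In Boyer--Lindquist coordinates,
\[
\rho^2\Box_g=\pa_r\Delta\pa_r-\Delta^{-1}(p\pa_t+a\pa_\varphi)^2+\Delta_{\Sph}+2a\pa_t\pa_\varphi+a^2\sin^2\theta\,\pa_t^2.
\]
\item On functions with dependence $e^{-i\omega t+im\varphi}$, $\omega\in\R$, this operator becomes $\pa_y\Delta\pa_y+K^2/\Delta-\cL$, where
\begin{gather*}
K=p\omega-am=k+k_1y+\omega y^2,\qquad k_1=2r_+\omega,\qquad k=k_1-am,\\
\la\cL U,U\ra=\|\pa_\theta U\|^2+\|(a\omega\sin\theta-m/\sin\theta)U\|^2.
\end{gather*}
The eigenvalues $\lambda$ of $\cL$ therefore satisfy
\begin{equation}\label{eq:lambda}
\sqrt\lambda\geq|m|-|\omega|.
\end{equation}
Put $\Lambda=(1+\omega^2+m^2+\lambda)^{1/2}$. We use the same letter for the operator $(1+\omega^2+m^2+\cL)^{1/2}$. It is elliptic on $\R_t\times\Sph$, so its powers define the spaces $H^j=H^j(\R_t\times\Sph)$.
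\item Let $\omega,k\neq0$, and let $S$ be a real primitive of $K/\Delta$. The equation
\begin{equation}\label{eq:ode}
(\Delta R')'+(K^2/\Delta-\lambda)R=0
\end{equation}
has \emph{outgoing} solutions $R_+\sim|K|^{-1/2}e^{iS}$ as $y\to\infty$ and $R_-\sim|K|^{-1/2}e^{-iS}$ as $y\to0$. Their Wronskian and the Green's function are
\[
\cW=\Delta(R_-R_+'-R_-'R_+),\qquad\mathcal G(y,y')=\cW^{-1}R_-(\min(y,y'))R_+(\max(y,y')).
\]
\item We use the following qualitative consequence of the work of Dafermos, Rodnianski and Shlapentokh-Rothman \cite[Theorems~3.1, 3.2 and \S5]{DRSR}. Fix $d>0$ and $F\in\CIc(\{r>r_+\})$. Then the forward solution of $\rho^2\Box_g\psi=F$ and its derivatives are square integrable in $t$, locally in $r$. For almost every $\omega$ its separated Fourier coefficients are outgoing at both ends. When $\cW\neq0$ they are thus obtained by integrating those of $F$ against $\mathcal G$.
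\end{itemize}

\subsection{Statement and proof of the estimate}

\begin{prop}\label{prop:green}
Let $\varrho(y)=(y+|k|+|\omega|y^2)^{-1/2}$ and $l=1+|\log|k||+|\log|\omega||$. Then $|\cW|\gtrsim1$ and
\[
|\mathcal G(y,y')|\lesssim\Lambda^6l^2\varrho(y)\varrho(y').
\]
\end{prop}

By complex conjugation we may assume $\omega>0$. With $s=\log y$ and $u=(y+2d)^{1/2}R$, equation \eqref{eq:ode} becomes
\begin{equation}\label{eq:q}
u''+qu=0,\qquad q=B^2-(\lambda+\tfrac12)z+\tfrac14z^2,\qquad B=\frac K{y+2d},\quad z=\frac y{y+2d}.
\end{equation}
Primes on $u$ are $s$-derivatives. Write $E[u]=|u'|^2+|q||u|^2$.

\begin{lemma}\label{lem:der}
If $u''+qu=c\,\delta_{s'}$ on an interval $[s_-,s_+]$, where $c$ is a constant, then
\[
\sup|u'|\lesssim|c|+E[u](s_-)^{1/2}+E[u](s_+)^{1/2}.
\]
\end{lemma}

\begin{proof}
We first show that $q$ takes each value $q_0$ at most twice. With $\beta=k/(2d)$, the coefficients of the quartic $(y+2d)^2(q-q_0)$ are, in decreasing order,
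\[
\omega^2,\quad2k_1\omega,\quad k_1^2+2\omega k-\lambda-\tfrac14-q_0,\quad2d(2k_1\beta-\lambda-\tfrac12-2q_0),\quad4d^2(\beta^2-q_0).
\]
By Descartes' rule, three positive roots require the signs $+,+,-,+,-$. The last two signs give $q_0>\beta^2$ and $k>0$. The third and fourth then give $2k_1\beta>k_1^2+q_0>k_1^2+\beta^2$, which is impossible. Since $q\to\infty$ as $s\to\infty$, it follows that $q$ has no local maximum.

We may assume that $u$ and $c$ are real. Let $[s_1,s_2]\subset[s_-,s_+]$ be the closure of $\{q<0\}$, or a minimum point of $q$ if this set is empty. On $(s_2,s_+]$ we have $q,q'\geq0$. Thus $(u'^2+qu^2)^{1/2}$ is non-decreasing there, apart from a jump of size at most $|c|$. This bounds $u'$ on $[s_2,s_+]$, and $[s_-,s_1]$ is treated in the same way.

On $[s_1,s_2]$ we have $(u'^2)'=2|q|uu'$, and $uu'$ is non-decreasing away from $s'$. So $|u'|$ is largest at $s_1$, $s_2$ or $s'\pm0$. If $uu'\geq0$ at $s'+0$, then $|u'(s'+0)|\leq|u'(s_2)|$. If $uu'\leq0$ at $s'-0$, then $|u'(s'-0)|\leq|u'(s_1)|$. Otherwise $u'$ changes sign at $s'$, and $|u'(s'\pm0)|\leq|c|$.
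\end{proof}

We apply this with $s_\pm=\log y_\pm$, where, for a large constant $C_0$,
\[
y_-=\frac{k^2}{C_0\Lambda^2(|k|+d)},\qquad y_+=\frac{C_0\Lambda^2}{\omega}.
\]
On $(0,y_-]$ we have $|K|\approx|k|\approx\varrho^{-2}$, and on $[y_+,\infty)$ we have $K\approx\omega y^2\approx\varrho^{-2}$. On both intervals $\Delta|K'|\ll K^2$, and the Liouville--Green error integral
\[
\int\Big(\frac\lambda{|K|}+|K|^{-1/2}\big|(\Delta(|K|^{-1/2})')'\big|\Big)dy
\]
is $O(1/C_0)$. By \cite[Chapter~6]{Olver}, $|R_\pm|\lesssim|K|^{-1/2}$ and $|\Delta R_\pm'|\lesssim|K|^{1/2}$ on the respective interval. At $y_\pm$ we have $z\lesssim|B|\lesssim\Lambda^2$. So the solutions $u_\pm$ corresponding to $R_\pm$ satisfy
\begin{equation}\label{eq:edge}
E[u_\pm](s_\pm)\lesssim\Lambda^2,\qquad|u_+(s_+)|\lesssim1.
\end{equation}
Moreover $s_+-s_-\lesssim\Lambda l$, and $(y+2d)^{-1/2}\lesssim\Lambda\varrho(y)$ on $[y_-,y_+]$.

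The conserved flux $\im(\bar uu')$ equals $1$ for $u_+$ and $-\sgn k$ for $u_-$. Hence
\begin{equation}\label{eq:conn}
u_\mp=A_\pm u_\pm+A_\pm'\bar u_\pm,\qquad|A_\pm'|=|\cW|/2,\qquad|A_\pm|^2=|\cW|^2/4-\sgn k.
\end{equation}
In particular $|u_\mp|\leq(1+|\cW|)|u_\pm|$.

\begin{lemma}\label{lem:W}
We have $|\cW|\gtrsim1$.
\end{lemma}

\begin{proof}
For $k>0$, \eqref{eq:conn} gives $|\cW|\geq2$. Let $k<0$. Then $0<\omega<m/2$, $|k|\leq m$ and $\lambda\geq m^2/4$, so $\Lambda^2\approx\lambda$. Assume $|\cW|\leq1$. By \eqref{eq:edge}, \eqref{eq:conn} and Lemma~\ref{lem:der}, $|u_+'|\lesssim\Lambda$ on $[s_-,s_+]$.

Suppose that $q\leq-q_1^2$ on an interval $J\subset[s_-,s_+]$, with $q_1,|J|\gtrsim1$. Integrating $u_+''=|q|u_+$ over subintervals of length $\approx1$ gives $|u_+|\lesssim\Lambda$ on $J$. Since $(|u_+|^2)''\geq2q_1^2|u_+|^2$, evaluating the flux at the midpoint of $J$ gives
\begin{equation}\label{eq:tunnel}
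1\lesssim\Lambda^2e^{-q_1|J|/4}.
\end{equation}

\emph{Large $\lambda$.} Let $y_0$ be the positive zero of $K$, and let $y_1=\max(y_0,cd)$ with $c>0$ small. Since $\omega y_0\leq\sqrt{\omega|k|}\leq m$, we have $|K|\lesssim m(y-y_0)$ for $y_1\leq y\leq(1+c)y_1$. There also $(y-y_0)^2\leq c\Delta$ and $z\geq c/3$. So $K^2\leq\lambda\Delta/2$ and $q\leq-c\lambda/6$. This contradicts \eqref{eq:tunnel} unless $\lambda$ is bounded, and with it $m$, $\omega$ and $k$.

\emph{Small $\omega$.} For bounded $\lambda$ and small $\omega$ we have $q\leq-1/8$ on $C\leq y\leq1/(C\omega)$, with $C$ a large constant. By \eqref{eq:tunnel}, $\omega$ is bounded below.

\emph{The remaining range.} Now $(d,\omega,k,\lambda)$ lies in a compact set on which $\omega>0$, but which includes $d=0$ and $k=0$. We make the flux argument of \cite{PV} quantitative. Let $\phi=e^{-iS}R_-$ for $y>0$ and $\phi=0$ for $y<0$. Near $0$, $\phi$ is $y_+^{-ik/d}$ times a smooth function, so $\Delta\phi'+2iK\phi=O(y)$. Therefore
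\[
(\Delta\phi')'+2iK\phi'+iK'\phi-\lambda\phi=0
\]
holds on $\R$ in the sense of distributions. For $\hat\phi(\xi)=\int e^{-iy\xi}\phi\,dy$ this reads
\begin{gather}
(P_0\hat\phi')'-i\big(P_1\hat\phi'+(P_1\hat\phi)'\big)-(2k\xi+\lambda)\hat\phi=0,\label{eq:ft}\\
P_0=\xi(\xi+2\omega),\qquad P_1=d\,P_0+2\omega\xi.\notag
\end{gather}
The points $-2\omega$ and $0$ are regular singular, with exponents $\{0,4i\omega\}$ and $\{0,0\}$. Away from them, $\mathcal J=P_0\im(\overline{\hat\phi}\hat\phi')-P_1|\hat\phi|^2$ is locally constant.

As $y\to\infty$, $\phi$ has a differentiable asymptotic expansion with leading part
\[
\omega^{-1/2}\big(A_+y^{-1}+A_+'e^{i\theta_0}e^{-2i\omega y}y^{-1-4i\omega}\big),\qquad\theta_0\in\R.
\]
Hence $\hat\phi=-\omega^{-1/2}A_+\log|\xi|+O(1)$ near $0$. With $\eta=\xi+2\omega$ we also get
\[
\hat\phi=D+D_\pm|\eta|^{4i\omega}+o(1)\quad\text{as }\eta\to\pm0,\qquad|D_\pm|\lesssim|A_+'|,
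\]
where $D$ is the same on both sides. These are the leading coefficients of the Frobenius expansions, and inserting them gives $\mathcal J=4\omega^2(|D|^2-|D_-|^2)$ for $\xi<-2\omega$.

As $\xi\to-\infty$ we have $\hat\phi=O(|\xi|^{-1})$, $\hat\phi'=O(\xi^{-2})$ and $P_1\geq0$. So $\mathcal J\leq0$ for $\xi<-2\omega$, that is, $|D|\leq|D_-|$. Finally, the connection coefficients of \eqref{eq:ft} across $(-2\omega,0)$ are continuous on our compact parameter set, since nothing degenerates at $d=0$ or $k=0$. Thus
\[
1\leq|A_+|\lesssim|D|+|D_+|\lesssim|A_+'|=|\cW|/2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:green}]
Fix $s'\in[s_-,s_+]$, and let
\[
u(s)=\cW^{-1}u_-(\min(s,s'))u_+(\max(s,s'))=(y+2d)^{1/2}(y'+2d)^{1/2}\mathcal G(y,y').
\]
Then $u''+qu=\delta_{s'}$, and $u=c_\pm u_\pm$ for $\pm(s-s')>0$. By \eqref{eq:conn} and Lemma~\ref{lem:W},
\[
|c_\pm|^2=|\cW|^{-2}|u_\mp(s')|^2\leq(1+|\cW|^{-1})|u(s')|\lesssim|u(s')|.
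\]
Lemma~\ref{lem:der} and \eqref{eq:edge} give $|u'|\lesssim1+\Lambda|u(s')|^{1/2}$. Integrating from $s_+$, we get $|u|\lesssim\Lambda^2l(1+|u(s')|^{1/2})$ on $[s_-,s_+]$. Taking $s=s'$ shows that $|u|\lesssim\Lambda^4l^2$ there and that $|c_\pm|\lesssim\Lambda^2l$.

This proves the estimate if $y$ or $y'$ lies in $[y_-,y_+]$. Otherwise it follows from $|\cW|\gtrsim1$, from $|R_\mp|\leq(1+|\cW|)|R_\pm|$, and from $|R_\pm|\lesssim\varrho$ on the respective end interval.
\end{proof}

\section{Non-trapping estimates on polynomially growing spaces}\label{s:nt}

\subsection{Notation and definitions}\label{ss:ntnot}

From now on $a=1$, $y=r-1$ and $\Delta=y^2$.

\begin{itemize}[leftmargin=0.8cm]
\item Define $x\in\R$ by $dx=p\,dr/\Delta$ and $x=0$ at $r=2$, so that $v=t+x$ and $\jx\approx y+y^{-1}$. Let $w=\Delta/p^2$. Then $w\approx\jx^{-2}$, $\sqrt w\leq1/4$ and $|\pa_xw|\lesssim w^{3/2}$. Spacetime integrals are with respect to $dt\,dx$ and the measure on $\Sph$.
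\item Let $X=\pa_t+p^{-1}\pa_\varphi$ and $Y=\sin\theta\,\pa_t+(\sin\theta)^{-1}\pa_\varphi$. If $\Psi=p^{1/2}\psi$, then $p^{1/2}w\rho^2\Box_g\psi=P\Psi$, where
\[
P=\pa_x^2-X^2+w\big((\sin\theta)^{-1}\pa_\theta\sin\theta\,\pa_\theta+Y^2\big)-V,\qquad V=p^{-1/2}\pa_x^2p^{1/2}=O(w).
\]
\item Let $L=X+\pa_x$ and $\Lb=X-\pa_x$. In ingoing coordinates $\Lb=-pw\pa_r$. Both $L\Lb$ and $\Lb L$ equal $X^2-\pa_x^2$ up to $O(w)\pa_\varphi$.
\item Fix a smooth function $H\geq1$ with $|H'|\leq1-w$, and with $H'=(1-w)\sgn x$ for $|x|\geq1$. Then $\tau=t-H(x)=t-|x|+O(1)$ has timelike differential. Let $\cU=\{\tau\geq\tau_0\}$, where $\tau_0\geq10$ is an absolute constant fixed in Lemma~\ref{lem:box}. Forward solutions with sources supported in $\cU$ are supported in $\cU$. There,
\[
t\approx\tau+\jx\lesssim\tau\jx.
\]
\item Derivatives along $\R_t\times\Sph$ are called \emph{tangential}. We write $|u|_j=\sum_{i\leq j}|\nabla^iu|$, with $\nabla$ the product connection on $\R_t\times\Sph$. The energy density is
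\[
e(u)=|Lu|^2+|\Lb u|^2+w(|\pa_\theta u|^2+|Yu|^2+|u|^2)\approx|Lu|^2+|\Lb u|^2+w|u|_1^2.
\]
The equivalence holds since $Y-\sin\theta\,X=(1-p^{-1}\sin^2\theta)(\sin\theta)^{-1}\pa_\varphi$.
\item The flows of $L$ and $\Lb$ act on $\R_t\times\Sph$ by isometries. If $P\Psi=f$ and $\Psi$ is supported in $\cU$, integration along $L$ therefore gives
\begin{equation}\label{eq:transport}
|\Lb\Psi|_j(t,x)\lesssim\int_{-\infty}^x\big(|f|_j+w|\Psi|_{j+2}\big)(t-|x-x'|,x')\,dx',
\end{equation}
with suprema over $\Sph$ understood. The same holds for $L\Psi$, with $\int_x^\infty$. Both estimates also hold with $H^j$ norms in place of $|\cdot|_j$.
\end{itemize}

\subsection{Setup, statement and proof of the result}

We use the weights
\[
(\fa,\fb,\fc)=\begin{cases}\big((\jx/t)^{1/2},\ t/\tau,\ 1\big),&x\leq0,\\ \big(t^{-1/2},\ 1,\ \jx^{1/2}\big),&x>0,\end{cases}
\]
and we put $\mathcal E_n(\Psi)=|L\Psi|_{2n}+\fb|\Lb\Psi|_{2n}+\jx^{-1}|\Psi|_{2n+1}$. Call a smooth function $u$ \emph{admissible} if it is supported in $\cU$, all its derivatives are polynomially bounded, and $|u|_j+|\pa_xu|_j\leq C_jt$ for every $j$.

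\begin{thm}\label{thm:nt}
There is an absolute constant $b\geq10$ such that for every $n$ and every admissible $\Psi$,
\[
\|t^{-b}\fa\,\mathcal E_n(\Psi)\|_{L^2}\leq C_n\big\|t^{1-b}\fc\,|P\Psi|_{2n}\big\|_{L^2}+C_n\|t^{1-b}\Psi\|_{L^2}.
\]
\end{thm}

We prove two estimates, each of which gains a factor $b$. They are glued in the region $-x\approx t\approx\tau$, where all three weights are comparable to $1$.

\begin{lemma}\label{lem:box}
For $\tau_0$ large, all large $b$, and admissible $u$ supported in $x\leq-t/4$,
\[
\int t^{-2b}\big(b\,e(u)+\fb^2|\Lb u|^2\big)\leq C\int t^{2-2b}|Pu|^2,
\]
with $C$ independent of $b$.
\end{lemma}

\begin{proof}
On the support of $u$ we have $\tau\approx v\leq t$ and $\sqrt w\approx t^{-1}$. Take $u$ real. Let $a_1=t^{1-2b}$ and $a_2=t^{2-2b}/v$, and integrate $Pu$ against $-2(a_1Lu+a_2\Lb u)$. Apart from the terms $O(w)\pa_\varphi u$ and $Vu$, integration by parts yields the integrand
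\begin{align*}
&-(\Lb a_1)|Lu|^2-(La_2)|\Lb u|^2-\big(L(wa_1)+\Lb(wa_2)\big)(|\pa_\theta u|^2+|Yu|^2)\\
&\qquad+2w\sin\theta\,Yu\,(\pa_ta_1\,Lu+\pa_ta_2\,\Lb u).
\end{align*}
Since $\Lb v=0$ and $Lv=2$, for large $b$ the first line is at least a constant times
\[
t^{-2b}\Big(b|Lu|^2+b\frac tv\big(|\Lb u|^2+w|\pa_\theta u|^2+w|Yu|^2\big)+\frac{t^2}{v^2}|\Lb u|^2\Big).
\]
We have $|\pa_ta_1|\lesssim bt^{-2b}$ and $|\pa_ta_2|\lesssim t^{-2b}(bt/v+t^2/v^2)$. So the second line is $O(1/\tau_0)$ times this expression, and we fix $\tau_0$ so that it is absorbed.

The zeroth order part of $e(u)$ is controlled by
\[
(2b-1)\int t^{-2b}wu^2=2\int t^{1-2b}wu\,Xu\lesssim\int t^{-2b}e(u).
\]
The omitted terms and the source contribute at most
\[
C\int t^{-2b}\big(e(u)^{1/2}+t|Pu|\big)\big(|Lu|+\fb|\Lb u|\big).
\]
The lemma follows by Cauchy--Schwarz when $b$ is large.
\end{proof}

\begin{lemma}\label{lem:charge}
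For admissible $u$, all $\nu>0$ and all $N$,
\begin{multline*}
\nu^2\int\min(1,\nu t)\fa^2e(u)e^{-2\nu t}\\
\leq C\int(1+\nu t)\fc^2|Pu|^2e^{-2\nu t}+C_N(1+\nu)^2\|e^{-\nu t}u\|^2_{L^2_xH^{-N}},
\end{multline*}
with $C$ independent of $N$ and both constants independent of $\nu$.
\end{lemma}

\begin{proof}
Let $U(x),F(x)\in L^2(\Sph)$ be the Fourier transforms of $e^{-\nu t}u$ and $e^{-\nu t}Pu$ at the frequency $(\omega,m)$. In this proof norms are those of $L^2(\Sph)$, and primes and integrals refer to $x$. With $\kappa=\omega-m/p$,
\begin{equation}\label{eq:F}
\begin{gathered}
F=U''+\big(\kappa^2-w\cL-V-\nu^2(1-w\sin^2\theta)\big)U+2i\nu\tilde\kappa U,\\
\tilde\kappa=\kappa-w(\omega\sin^2\theta-m).
\end{gathered}
\end{equation}
Let $\kappa_0=\sqrt w|m|/10$ and $\mu=(\kappa^2+\kappa_0^2+\nu^2)^{1/2}$. Since $|\kappa'|\lesssim w|m|$, we have $|\mu'|\lesssim\sqrt w\mu$. Put
\[
E=\|U'\|^2+\mu^2\|U\|^2+w\la\cL U,U\ra+w\|U\|^2.
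\]
Then $w\|\Lambda U\|^2\lesssim E$, so $E$ controls the Fourier transforms of all the terms in $e(u)$.

\emph{Step 1: the multiplier.} Let $\chi$ be smooth, odd and non-decreasing, with $\chi=1$ on $[1,\infty)$. Put $h=\chi(\kappa/\kappa_0)$ if $m\neq0$, and $h=\sgn\omega$ if $m=0$. On the set $Z=\{x:|\kappa|\leq2\kappa_0\}$ we have $|\omega|\leq\frac{11}{20}|m|$. By \eqref{eq:lambda},
\begin{equation}\label{eq:ell}
\cL\geq m^2/5,\qquad\kappa^2\leq w\cL/5\qquad\text{on }Z.
\end{equation}
Also $|h'|\lesssim\sqrt w$, and $h'$ is supported in $Z_0=\{|\kappa|\leq\kappa_0\}$.

Integrate by parts in $\int\big(\im\la F,hU\ra-\nu\mu^{-1}\re\la F,U\ra\big)$. Apart from the terms containing $h'$, $\mu'$ or $V$, the integrand is $\nu\mu^{-1}$ times
\[
2h\mu\la\tilde\kappa U,U\ra+\|U'\|^2+w\la\cL U,U\ra-\kappa^2\|U\|^2+\nu^2\la(1-w\sin^2\theta)U,U\ra.
\]
Since $\|(\omega\sin^2\theta-m)U\|^2\leq\la\cL U,U\ra$ and $\sqrt w\leq1/4$, this is at least
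\[
\|U'\|^2+\tfrac34w\la\cL U,U\ra+\big(2h\kappa\mu-\kappa^2-\tfrac14\mu^2+\tfrac{15}{16}\nu^2\big)\|U\|^2.
\]
Outside $Z_0$ the last bracket is at least $\mu^2/4$. On $Z_0$ it is at least $\frac{11}{16}\nu^2-\frac32\kappa_0^2$, while $w\cL\geq20\kappa_0^2$. Using $\nu\leq\mu$ and Cauchy--Schwarz, we obtain
\begin{equation}\label{eq:step1}
\nu\int\frac E\mu\lesssim\frac1\nu\int\frac{\|F\|^2}\mu+\nu\int\frac{w\|U\|^2}\mu+\int_{Z_0}\sqrt w\,\frac E\mu.
\end{equation}
The last term is absent if $m=0$.

\emph{Step 2: the elliptic region.} Let $m\neq0$ and $\gamma=\sqrt w\,\mu^{-1}(1+\nu/\sqrt w)^{-4}$. For every $\delta>0$,
\begin{equation}\label{eq:gamma}
\frac{\sqrt w}\mu\leq\frac{\delta\nu}\mu+C_\delta\gamma,\qquad\frac\gamma w\lesssim\frac1{\nu\mu},\qquad\gamma\Big(\nu^2+\frac{\nu^4}w\Big)\lesssim\frac{\nu w}\mu,
\end{equation}
and $|\gamma'|\lesssim\sqrt w\gamma$. So it suffices to estimate $\int_{Z_0}\gamma E$.

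Write \eqref{eq:F} as $U''+(\kappa^2-w\cL-V)U=\tilde F$. On $Z$,
\[
\|\tilde F\|\lesssim\|F\|+(\nu\sqrt w|m|+\nu^2)\|U\|.
\]
Expand $U$ and $\tilde F$ in eigenfunctions of $\cL$, with coefficients $U_j,\tilde F_j$ and eigenvalues $\lambda_j$. Let $0\leq\zeta\leq1$ be a smooth function of $\kappa/\kappa_0$ which is $1$ on $Z_0$ and supported in $Z$; then $|\zeta'|\lesssim\sqrt w$. Multiplying by $\gamma\zeta^{2M}\bar U_j$ and using \eqref{eq:ell} gives
\[
\int\gamma\zeta^{2M}\big(|U_j'|^2+w\lambda_j|U_j|^2\big)\lesssim\int_Z\frac{\gamma|\tilde F_j|^2}{wm^2}+M^2\int\gamma\zeta^{2M-2}w|U_j|^2,
\]
with a constant independent of $M$. In the last term we use
\[
M^2\zeta^{2M-2}\leq\delta\lambda_j\zeta^{2M}+C_{M,\delta}\lambda_j^{1-M},
\]
and absorb the first part. On $Z$ we have $\cL\approx\Lambda^2$ and $E\lesssim\|U'\|^2+w\la\cL U,U\ra+\nu^2\|U\|^2$. Take $M=N+2$ and sum over $j$. By \eqref{eq:gamma},
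\[
\int_{Z_0}\gamma E\lesssim\frac1\nu\int\frac{\|F\|^2}\mu+\nu\int\frac{w\|U\|^2}\mu+C_N\int\frac{\|\Lambda^{-N-1}U\|^2}\mu.
\]
Insert this in \eqref{eq:step1}, and use $w\|U\|^2\leq\delta E+C_{N,\delta}\|\Lambda^{-N-1}U\|^2$. The result is
\begin{equation}\label{eq:step2}
\nu^2\int\frac E\mu\leq C\int\frac{\|F\|^2}\mu+C_N(1+\nu)\int\|\Lambda^{-N-1}U\|^2.
\end{equation}

\emph{Step 3: the weights.} Multiply \eqref{eq:step2} by the number
\[
A=|\omega-m/2|+\nu(1+|m|)\lesssim(1+\nu)\Lambda.
\]
For $x\leq0$ we have $\mu\approx|\omega-m/2|+|m|/\jx+\nu$, and hence
\[
\min(1,\nu\jx)\lesssim A/\mu\lesssim1+\nu\jx.
\]
For $x>0$ we have $\min(1,\nu)\lesssim A/\mu\lesssim(1+\nu)\jx$. These bounds do not depend on $(\omega,m)$, so Plancherel's theorem applies. The lemma follows, since $\jx\lesssim t$ on $\cU$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nt}]
Integrate the estimate of Lemma~\ref{lem:charge} against $\nu^{2b-3}d\nu$ over $(0,\infty)$, and substitute $\sigma=\nu t$. For the probability measure proportional to $\sigma^{2b-3}e^{-2\sigma}d\sigma$, the mean of $1+\sigma$ is $b$, and that of $\sigma^2\min(1,\sigma)$ is $\gtrsim b^2$. Thus
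\begin{equation}\label{eq:neck}
b\int t^{-2b}\fa^2e(u)\leq C\int t^{2-2b}\fc^2|Pu|^2+\mathcal R(u),
\end{equation}
where $C$ is absolute and
\[
\mathcal R(u)=C_{N,b}\int_0^\infty\nu^{2b-3}(1+\nu)^2\|e^{-\nu t}u\|_{L^2_xH^{-N}}^2\,d\nu.
\]

Let $\chi_1+\chi_2=1$ be a smooth partition of unity in $x/t$, with $\chi_1=1$ for $x\leq-t/2$ and $\chi_1=0$ for $x\geq-t/4$. Then $|[P,\chi_i]u|\lesssim t^{-1}e(u)^{1/2}$, and $\fa\approx\fc\approx1$ on the support of the commutator. Also $\fb\approx1$ on the support of $\chi_2$. Apply Lemma~\ref{lem:box} to $\chi_1u$ and \eqref{eq:neck} to $\chi_2u$. The commutators contribute $C\int t^{-2b}\fa^2e(u)$ with $C$ absolute, and we fix $b$ so large that this is absorbed. We get
\[
\int t^{-2b}\fa^2\big(e(u)+\fb^2|\Lb u|^2\big)\lesssim\int t^{2-2b}\fc^2|Pu|^2+\mathcal R(\chi_2u).
\]

The operator $Q=1-\pa_t^2-\Delta_{\Sph}-\sin^2\theta\,\pa_t^2$, built from Carter's operator, commutes with $P$, $L$ and $\Lb$. Take $u=\Psi$ and $u=Q^n\Psi$, with $N=2n$. In both cases
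\[
\|e^{-\nu t}\chi_2u\|_{L^2_xH^{-2n}}\leq C_n(1+\nu)^{2n}\|e^{-\nu t}\Psi\|_{L^2},
\]
so $\mathcal R(\chi_2u)\leq C_n\|t^{1-b}\Psi\|_{L^2}^2$. Finally, $Q$ is elliptic on $\R_t\times\Sph$, and the weights are essentially constant on unit time intervals. Interior elliptic estimates for $L\Psi$, $\Lb\Psi$ and $\Psi$ complete the proof.
\end{proof}

\section{Nonlinear waves}\label{s:nl}

\subsection{Function spaces and the linear estimate}

We first pass to the extremal limit in Proposition~\ref{prop:green}.

\begin{lemma}\label{lem:lossy}
Let $0<\delta<1/2$ and $f\in\CIc$. The forward solution of $P\Psi=f$ satisfies
\begin{align}
\sup_{\R_t\times\Sph}|\Psi|_j(\cdot,x)&\lesssim\jx^{1/2}\int\la x'\ra^\delta\|f(\cdot,x')\|_{H^{j+10}}\,dx',\label{eq:a}\\
\|\Psi(\cdot,x)\|_{H^j}&\lesssim\jx^\delta\iint\la x'\ra^{1/2}\sup_{\Sph}|f|_{j+10}\,dt\,dx'.\label{eq:b}
\end{align}
\end{lemma}

\begin{proof}
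Write $f=p^{1/2}wF$, so that $f\,dx=p^{-1/2}F\,dr$. Keep $F$ fixed, and first solve $\rho^2\Box_g\psi=F$ on the subextremal spacetime with small $d>0$. By the last item of Section~\ref{ss:resnot} and Proposition~\ref{prop:green}, at almost every frequency
\[
\|\Lambda^i\hat\psi(y)\|_{L^2(\Sph)}\lesssim l^2\varrho(y)\int\varrho(y')\|\Lambda^{i+6}\hat F(y')\|_{L^2(\Sph)}\,dy'.
\]
With $\varkappa=\min(|k|,|\omega|,1)$ we have
\[
p^{1/2}\varrho\lesssim\min\big((y+y^{-1})^{1/2},\varkappa^{-1/2}\big)\leq(y+y^{-1})^\delta\varkappa^{-1/2+\delta}.
\]
Moreover, uniformly in $d$,
\[
\sum_m\int l^4\varkappa^{-1+2\delta}(1+\omega^2+m^2)^{-2}\,d\omega\lesssim1.
\]
For \eqref{eq:a}, use the bound containing $\varkappa$ at $y'$, and estimate the $L^1$ norm in $(\omega,m)$ by Cauchy--Schwarz. For \eqref{eq:b}, use it at $y$, and bound $\hat F$ by the $L^1$ norm in $t$. This proves both estimates for $d>0$, with $y+y^{-1}$ in place of $\jx$.

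As $d\to0$, the solutions converge smoothly on compact subsets of $\{r>1\}$, by finite speed of propagation and continuous dependence on the coefficients. Fatou's lemma gives the result.
\end{proof}

By \eqref{eq:a}, \eqref{eq:transport} and the equation, the forward solution is admissible if $f\in\CIc(\cU)$.

Let $G=\Lb$ for $x\leq0$ and $G=L$ for $x>0$; this derivative decays faster. Put
\[
W=\Big(\frac{\jx}{t\tau}\Big)^{1/2}\approx\frac{\min(\tau,\jx)^{1/2}}\tau,\qquad W_G=\frac{\tau^{1/2}}{t^{3/2}\jx^{1/2}}.
\]
Fix $\alpha\in(0,1/12]$, $\delta=\alpha/3$, and an integer $n\geq28(b+2)/\delta$. Such a choice is possible because $b$ does not depend on $n$. For functions supported in $\cU$, define
\begin{align*}
\|\Psi\|_\cX&=\sup\tau^{-\alpha}\Big(\frac{|\Psi|_{n+1}}W+\tau|L\Psi|_n+\tau|\Lb\Psi|_n+\frac{|G\Psi|_n}{W_G}\Big)+\|t^{-b}\fa\,\mathcal E_n(\Psi)\|_{L^2},\\
\|f\|_\cY&=\sup t^2\tau^{3/4}|f|_n+\big\|t^{1-b}\fc\,|f|_{2n}\big\|_{L^2}.
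\end{align*}

\begin{prop}\label{prop:lin}
For smooth $f\in\cY$, the forward solution of $P\Psi=f$ satisfies $\|\Psi\|_\cX\lesssim\|f\|_\cY$.
\end{prop}

\begin{proof}
Cutting off $f$ in $t$ and using causality, we may assume that $f\in\CIc(\cU)$ and $\|f\|_\cY=1$.

On the product of $\Sph$ with a unit square in $(t,x)$, the norm of $f$ is $O(t^{-2}\tau^{-3/4})$ in $L^2_xH^n$ and $O(t^{b-1})$ in $L^2_xH^{2n}$. Interpolating to $H^{n+28}$ and using Sobolev embedding, we get
\begin{equation}\label{eq:mid}
|f|_{n+26}\lesssim t^{-2+\delta}\tau^{-3/4}
\end{equation}
in the norm of $L^2_xL^\infty_{t,\Sph}$ on each such set. This suffices, as \eqref{eq:mid} is only used under an integral in $x$.

\emph{Step 1: decay in $\tau$.} By \eqref{eq:mid}, the integral in \eqref{eq:b} is bounded by a multiple of $\int\jx^{-5/4+\delta}dx<\infty$. Thus $\|\Psi\|_{H^{n+16}}\lesssim\jx^\delta$. Also $\|f\|_{H^{n+14}}\lesssim\jx^{-2+\delta}$. Together with the $H^j$ form of \eqref{eq:transport}, this gives
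\begin{equation}\label{eq:src}
\|\tau f\|_{H^{n+14}}+\|G\Psi\|_{H^{n+14}}+w\|\Psi\|_{H^{n+15}}\lesssim\jx^{-1+\delta}.
\end{equation}

Since $G\tau=w$ for $|x|\geq1$, and $L+\Lb=2X$ is tangential,
\[
|[P,\tau]\Psi|_j\lesssim|G\Psi|_j+w|\Psi|_{j+1}.
\]
To estimate $\tau\Psi$ at time $t=T$, cut off the source in $P(\tau\Psi)=\tau f+[P,\tau]\Psi$ to $t\leq2T$, where $\jx\lesssim T$. Then \eqref{eq:a} and \eqref{eq:src} give
\begin{equation}\label{eq:crude}
|\Psi|_{n+4}\lesssim t^{2\delta}\jx^{1/2}\tau^{-1}.
\end{equation}

\emph{Step 2: the two ends.} Where $\jx\geq\tau$, we have $\la x'\ra\approx t$ along the ray in \eqref{eq:transport}. So \eqref{eq:mid} and \eqref{eq:crude} give $|G\Psi|_{n+2}\lesssim\jx^{-3/2+\alpha}$ there. Integrate this along $G$, starting from $\jx\approx\tau$; on the way $\tau$ changes by $O(1)$. With \eqref{eq:crude} in the region $\jx\lesssim\tau$, we obtain everywhere
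\begin{equation}\label{eq:psi}
|\Psi|_{n+2}\lesssim\tau^\alpha W.
\end{equation}

Now apply \eqref{eq:transport} again, with \eqref{eq:psi} and $|f|_n\lesssim t^{-2}\tau^{-3/4}$. For $G\Psi$, the source contributes $t^{-2}\tau^{1/4}\lesssim W_G$. The term $w|\Psi|_{n+2}$ contributes $t^{-2}\tau^{1/2+\alpha}$ if $\jx\geq\tau$, and $t^{-1+\alpha}\jx^{-1/2}$ otherwise. Hence $|G\Psi|_n\lesssim\tau^\alpha W_G$.

For the other null derivative, the ray continues past $x=0$, with $\tau$ essentially constant. On that part the integrand is $O(\tau^{-1+\alpha}\jx^{-3/2})$. So $|L\Psi|_n+|\Lb\Psi|_n\lesssim\tau^{-1+\alpha}$.

\emph{Step 3: top order.} By \eqref{eq:psi}, $\|t^{1-b}\Psi\|_{L^2}\lesssim1$. Theorem~\ref{thm:nt} bounds the remaining part of $\|\Psi\|_\cX$.
\end{proof}

\subsection{Proofs of the main results}

The standard substitution $\psi^A\mapsto\psi^A-\frac12\Gamma^A_{BC}(0)\psi^B\psi^C$ preserves the form of \eqref{eq:main}, and reduces both theorems to the case $\Gamma(0)=0$. It changes data of size $\ep$ by $O(\ep^2)$. In terms of $\Psi=p^{1/2}\psi$, the equation is then $P\Psi=\cN(\Psi)$, where, with indices suppressed,
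\[
\cN(\Psi)=p^{-1/2}\Gamma(\psi)\Big(-(L\Psi-rw\Psi)(\Lb\Psi+rw\Psi)+w\,\pa_\theta\Psi\,\pa_\theta\Psi+w\,Y\Psi\,Y\Psi\Big).
\]

\begin{lemma}\label{lem:cubic}
If $\|\Psi\|_\cX,\|\Psi'\|_\cX\leq\ep$ with $\ep$ small, then
\[
\|\cN(\Psi)-\cN(\Psi')\|_\cY\lesssim\ep^2\|\Psi-\Psi'\|_\cX.
\]
\end{lemma}

\begin{proof}
Since $\Gamma(0)=0$, $\cN(\Psi)$ is a sum of terms
\[
p^{-1}\Psi\,L\Psi\,\Lb\Psi\qquad\text{and}\qquad p^{-1/2}w\,\Psi\Psi_1\Psi_2,\quad\Psi_i\in\{\Psi,\nabla\Psi,L\Psi,\Lb\Psi\}.
\]
Their coefficients are smooth in $\psi$ and have bounded tangential derivatives. Differentiating a coefficient only adds factors $\nabla^i\psi$. The estimates below are multilinear, so it suffices to treat factors of norm $1$ in $\cX$.

At low order we use $\tau^{-1}\lesssim W\lesssim\tau^{-1/2}$. The two types of terms are bounded by
\[
\tau^{3\alpha}\big(W\tau^{-1}W_G+wW^3\big)\lesssim t^{-2}\tau^{-1+3\alpha}\leq t^{-2}\tau^{-3/4}.
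\]

After $2n$ tangential differentiations, at most one factor carries more than $n$ of them. Bound that factor using $\mathcal E_n$, and the others pointwise. The coefficient of $\mathcal E_n$ is then at most $C\tau^{2\alpha}$ times the following.
\[
\begin{array}{l|cc}
\text{top order factor}&x\leq0&x>0\\ \hline
L\Psi,\text{ first type}&WW_G&p^{-1}W\tau^{-1}\\
\Lb\Psi,\text{ first type}&W\tau^{-1}\fb^{-1}&p^{-1}WW_G\\
\Psi,\text{ first type}&\jx\tau^{-1}W_G&p^{-1}\jx\tau^{-1}W_G\\
\text{any, second type}&\jx^{-1}W^2&p^{-1/2}\jx^{-1}W^2
\end{array}
\]
Recall that $t\lesssim\tau\jx$, and that $p\approx1$ for $x\leq0$ while $p\approx\jx^2$ for $x>0$. So every entry is $O(p^{-1/2}W/t)$. Finally,
\[
\tau^{2\alpha}p^{-1/2}W/t\lesssim p^{-1/2}\jx^{1/2}t^{-3/2}\approx\fa/(t\fc),
\]
which is the bound required for the $L^2$ part of the norm on $\cY$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
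Take $s=2n+6$. By the local theory there is a solution $\psi_{\rm loc}$ on $\{0\leq v-r\leq1,\ r\geq1\}$. It has compact support and size $O(\ep)$ in $\mathcal C^{2n+2}$. After a translation in $t$ depending only on $R$, its support lies in $\cU$.

Let $\chi_0$ be a smooth function of $v-r$ which is $0$ below $1/3$ and $1$ above $2/3$. Put $\Psi_0=p^{1/2}\chi_0\psi_{\rm loc}$ and $f_0=P\Psi_0-\cN(\Psi_0)$. Then $f_0$ vanishes outside $1/3\leq v-r\leq2/3$, and we extend it by zero. It is $w$ times a function which is smooth up to the horizon, and on its support $\tau$ is bounded and $w\approx t^{-2}$. Hence $\|f_0\|_\cY\lesssim\ep$.

By Proposition~\ref{prop:lin} and Lemma~\ref{lem:cubic}, for small $\ep$ the Picard iteration for
\begin{equation}\label{eq:fix}
P\Psi=f_0+\cN(\Psi)
\end{equation}
converges to a solution with $\|\Psi\|_\cX\lesssim\ep$. By local uniqueness, $\Psi=\Psi_0$ for $v-r\leq1$. So $\psi=p^{-1/2}\Psi$ continues $\psi_{\rm loc}$ to the entire future of $\Sigma$ in $r>1$.

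The first estimate of the theorem is the bound $|\Psi|\lesssim\ep\tau^\alpha W$. In $r\leq2$,
\[
|\pa_r\Psi|\approx\jx^2|\Lb\Psi|\lesssim\ep\jx^2\tau^\alpha W_G\lesssim\ep\tau^{1/2+\alpha},
\]
which gives the second. In particular, $\psi$ and all its first derivatives in ingoing coordinates are bounded up to the horizon whenever $v-r$ is bounded. The continuation criterion for semilinear wave equations now shows that $\psi$ is smooth on $\{v\geq r,\ r\geq1\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
We test the equation against a mode at the superradiant threshold. Take $(\omega,m)=(1,2)$, so that $k=0$, and let $\lambda$ be the lowest eigenvalue of $\cL$, with eigenfunction $S_0(\theta)e^{2i\varphi}$ and $S_0$ real. The trial function $\sin^2\theta\,e^{2i\varphi}$ gives $\lambda\leq3$.

In \eqref{eq:q} with $d=0$ we have $q=(y+2)^2-\lambda-1/4$. This tends to a positive limit exponentially fast as $s\to-\infty$, so all solutions are bounded there, together with their derivatives. Thus
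\[
\Xi=e^{it-2i\varphi}S_0(\theta)p^{1/2}R_+(y)
\]
solves $P\Xi=0$ and satisfies
\begin{align*}
|\Xi|_1&\lesssim\jx^{1/2},&|L\Xi|+|\Lb\Xi|&\lesssim\jx^{-1/2},&&x\leq0,\\
|\Xi|_1&\lesssim1,&|\Lb\Xi|&\lesssim\jx^{-1},&&x\geq0.
\end{align*}
In particular, $f\mapsto\int\Xi f$ is continuous on $\cY$.

Define $I(\psi_0,\psi_1)$ to be the first component of $\int\Xi\,P(p^{1/2}\chi_0\psi_{\rm lin})$, where $\psi_{\rm lin}$ solves the linear wave equation with these data. For data supported in $r>1$, Green's formula identifies this with their symplectic pairing with $p^{-1/2}\Xi$. So $I$ is not the zero functional. For data $\ep(\psi_0,\psi_1)$ as in the theorem, \eqref{eq:fix} shows that the first component of $\int\Xi\,P\Psi$ is $\ep I(\psi_0,\psi_1)+O(\ep^2)$. This is non-zero for small $\ep$, which we now fix.

Let $\chi_T$ be a smooth function of $(t+H(x))/T$ which is $1$ below $1$ and $0$ above $2$. Its support meets $\cU$ in a compact set. Hence
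\begin{equation}\label{eq:pair}
\int\Psi\,[P,\chi_T]\Xi=\int\chi_T\Xi\,P\Psi\longrightarrow\int\Xi\,P\Psi\neq0\qquad\text{as }T\to\infty.
\end{equation}
For $x\geq0$ we have $\Lb\chi_T=O(w/T)$, so $|[P,\chi_T]\Xi|\lesssim T^{-1}\jx^{-1}$. Since $|\Psi|\lesssim\tau^{-1/2+\alpha}$, this region contributes $o(1)$ to the left hand side.

For $x\leq0$ we have $|[P,\chi_T]\Xi|\lesssim T^{-1}\jx^{-1/2}$. Let
\[
M_T=1+\sup_{\tau\leq2T,\ r\leq2}|\pa_r\psi|,\qquad x_T=T^{1-3\alpha}.
\]
For $-x_T\leq x\leq0$ use the bound $|\Psi|\lesssim\tau^\alpha W$. For $x<-x_T$, integrate $|\Lb\Psi|\lesssim wM_T$ from $x=-x_T$. In both cases, for $\tau\leq2T$,
\[
|\Psi|\lesssim T^\alpha x_T^{1/2}\tau^{-1}+M_T/x_T.
\]
So the region $x\leq0$ contributes at most a constant times
\[
T^{-1/2}\big(T^\alpha x_T^{1/2}\log T+TM_T/x_T\big)=T^{-\alpha/2}\log T+T^{-1/2+3\alpha}M_T.
\]
By \eqref{eq:pair}, $M_T\gtrsim T^{1/2-3\alpha}$ for all large $T$.
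\end{proof}

\end{document}
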